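\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title{TWO INVOLUTIONS, THREE ENSEMBLES:\\ STRUCTURAL INVARIANCE AND TIME REVERSAL}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Structural invariance assigns the Circular Orthogonal Ensemble to a spinless chaotic map whose only symmetry is time reversal. We show that this rule is incomplete and find its correct form for deformations of affine Anosov maps of the torus. Such a map is a product of two involutions. According as none, one or both of them lack fixed points, the admissible boundary conditions lead to the orthogonal, unitary and symplectic ensembles in the proportions $1:0:0$, $1:1:0$ or $1:2:1$. For $\hbar$-independent families of finitely smooth Anosov maps with five or more degrees of freedom, we prove that almost every individual map has these statistics, for all correlation functions and over a polynomially growing number of level spacings.
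\end{abstract}

\section{Introduction}

Our aim is to decide which random matrix ensemble describes a chaotic map that is time-reversal invariant (TRI), and to prove the answer for individual maps. The guiding idea is the structural invariance of Leyvraz and Seligman \cite{LS}. One lets act on a system all transformations that preserve its relevant properties, equips the orbit with an invariant measure, and expects the system to be typical of it. For a TRI map, with time reversal represented by complex conjugation, the quantum action is $U\to WUW^t$. Taking $U$ to be symmetric, they arrive at the Circular Orthogonal Ensemble (COE) for all correlation functions, in agreement with the conjecture of Bohigas, Giannoni and Schmit \cite{BGS}. They point out that the argument is heuristic and that it lacks a measure on the classical maps.

A small example shows that something else is missing too. The Anosov map
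\begin{equation}\label{ex}
(q,p)\longmapsto(3q+2p,\;4q+3p+\tfrac12)\pmod 1
\end{equation}
is reversed by $p\to-p$. For Planck's constant $h=1/n$, with $n$ even and periodic wave functions, the usual quantization through the generating function gives
\[
U_{j'j}=\frac{(-1)^{j'}}{\sqrt{2n}}\,e^{2\pi i(3j^2-2jj'+3j'^2)/4n}\,\bigl[1+(-1)^{j+j'+n/2}\bigr].
\]
This matrix is symmetric if $4$ divides $n$, but \emph{antisymmetric} if $n\equiv2\pmod 4$. The action $U\to WUW^t$ preserves antisymmetry, so no deformation of this kind removes it. We shall see that the statistics are then those of the Circular Unitary Ensemble (CUE). A variant of the example gives Kramers degeneracy and the Circular Symplectic Ensemble (CSE).

Several departures from the COE rule are already known. Half-integer spin produces the CSE in tops \cite{Scharf} and in cat maps \cite{KMM}. Unitary symmetries with complex or pseudoreal representations produce unitary or symplectic sectors \cite{LS,LSS,JMS}. A phase space divided into two parts exchanged by time reversal can do the same \cite{Gutkin,AG}. Quantization may also break a classical symmetry \cite{SVG}, or create arithmetical pseudo-symmetries for certain kicked cat maps \cite{KM}; the latter is the closest relative of our effect. The mechanism studied here needs no spin and no unitary symmetry, the dynamics is uniformly hyperbolic, and the effect is stable under deformation. Moreover, the level statistics in these works rest on numerical or semiclassical evidence. The nearest rigorous result in the literature that we have found is that of Moy \cite{Moy}. It gives random matrix fluctuations for $\hbar$-dependent random perturbations of Anosov Hamiltonians, in windows far wider than the level spacing.

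We obtain both the corrected rule and a proof of it on the scale of the spacing. The exact statements (the classification, the degeneracies and the invariant ensembles) hold in every dimension and include analytic maps. The statement about almost every individual $\hbar$-independent map needs finite smoothness and at least five degrees of freedom.

In Sec.~2 we attach two signs to a TRI map and compute them. Sec.~3 finds the ensemble belonging to each pair of signs and rules out hidden symmetries. In Sec.~4 we construct a measure on classical maps and state the almost sure result, whose proof is completed in Sec.~5. Sec.~6 discusses what remains open.

\section{Structural invariance for reversible maps}

The phase space is $\Gamma=\R^{2d}/\Lambda$, where $\Lambda=\Z^{2d}$, with points $\xi=(q,p)$ and symplectic form $\omega(u,v)=u_p\cdot v_q-u_q\cdot v_p$. A canonical map $C$ is TRI if $T_2CT_2=C^{-1}$ for some anticanonical involution $T_2$. Then $T_1=CT_2$ is a second anticanonical involution, and $C=T_1T_2$. The structural invariance group of \cite{LS} carries $C$ into the maps
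\begin{equation}\label{CS}
C_S=S\,T_1S^{-1}\,T_2 ,
\end{equation}
with $S$ canonical. It moves $T_1$ only within its conjugacy class. Whether $T_1$ has a fixed point is therefore a structural property, although the COE rule ignores it.

We start from affine involutions $T_i\xi=L_i\xi+b_i$, with $b_i$ rational and $A=L_1L_2$ hyperbolic, and we take $S$ to be Hamiltonian. The $L_i$ are antisymplectic integer matrices with $L_i^2=1$, and
\[
\ell_i=(1+L_i)b_i\in\Lambda .
\]
Throughout, $h=1/n$, where $n$ runs over the even integers with $nb_i\in\Lambda$.

We use the standard quantization of the torus \cite{BdB,KMR}. The translations $D(v)=\exp(2\pi in\,\omega(v,\hat\xi))$ obey
\[
D(u)D(v)=e^{i\pi n\omega(u,v)}D(u+v).
\]
A boundary condition is a character $\chi$ of $\Lambda$. The states with $D(l)\psi=\chi(l)\psi$ for all $l\in\Lambda$ form a space $\mathcal H_\chi$ of dimension $N=n^d$. Weyl quantization sends $e_k=e^{2\pi i\omega(k,\cdot)}$, $k\in\Lambda$, to $\Op(e_k)=D(k/n)$. As $k$ runs over $\Lambda/n\Lambda$, these operators form an orthonormal basis for the scalar product $N^{-1}\Tr X^*Y$.

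The eigenspaces of $L_i$ are transversal Lagrangian subspaces, so $L_i$ is conjugate to $p\to-p$ by a real symplectic matrix. Transporting complex conjugation, we obtain an antilinear involution $\mathcal L_i$ with $\mathcal L_iD(v)\mathcal L_i=D(L_iv)$. Put $\Theta_i=D(b_i)\mathcal L_i$. Since $\Theta_iD(l)\Theta_i^{-1}=D(L_il)$ for $l\in\Lambda$, the space $\mathcal H_\chi$ is preserved exactly when $\chi$ is trivial on $(1+L_i)\Lambda$. The \emph{admissible} boundary conditions, those preserved by both involutions, are thus the characters of
\[
Q=\Lambda\big/\bigl((1+L_1)\Lambda+(1+L_2)\Lambda\bigr).
\]
This group is finite, because $L_1$ and $L_2$ have no common fixed vector. On an admissible $\mathcal H_\chi$ the operator $\Theta_i$ is antiunitary, and
$\Theta_i\Op(f)\Theta_i^{-1}=\Op(\bar f\circ T_i)$. By Schur's lemma this relation fixes $\Theta_i$ up to a phase, which does not affect its square. From $\Theta_i^2=D(b_i)D(L_ib_i)$ we get
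\begin{equation}\label{sign}
\Theta_i^2=\epsilon_i=e^{i\pi n\,\omega(b_i,\ell_i)}\,\chi(\ell_i).
\end{equation}
Both factors are $\pm1$, since $nb_i\in\Lambda$ and $2\ell_i=(1+L_i)\ell_i$.

These signs are governed by the fixed points. The equation $L_i\xi+b_i=\xi+l$ is solvable exactly when $b_i-l$ lies in $\operatorname{im}(1-L_i)=\ker(1+L_i)$. Hence $T_i$ has a fixed point on $\Gamma$ if and only if $\ell_i\in(1+L_i)\Lambda$. In that case we may shift $b_i$ by a lattice vector to make $\ell_i=0$, and so $\epsilon_i=1$. Otherwise we call $T_i$ \emph{free}.

Suppose now that $a_1\ell_1+a_2\ell_2$ vanishes in $Q$, with $a_i\in\{0,1\}$. Then there are $l_1,l_2\in\Lambda$ with
\[
a_1\ell_1-(1+L_1)l_1=-a_2\ell_2+(1+L_2)l_2 .
\]
The left side is fixed by $L_1$ and the right side by $L_2$, so both are zero. Thus $a_i=0$ whenever $T_i$ is free. The vectors $\ell_i$ of the free involutions are therefore independent elements of order two in $Q$, and the homomorphism $\chi\mapsto(\chi(\ell_i))$ onto their possible signs is surjective. We have proved:

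\begin{theorem}\label{t1}
If $T_i$ has a fixed point, then $\epsilon_i=1$. If $\nu$ of the two involutions are free, each of the $2^\nu$ choices of their signs occurs for exactly a fraction $2^{-\nu}$ of the admissible boundary conditions.
\end{theorem}

If the unitary operator $W$ quantizes $S$, then $C_S$ is quantized by
\begin{equation}\label{UW}
U_W=J\Theta_2,\qquad J=W\Theta_1W^{-1},
\end{equation}
and a direct multiplication gives
\begin{equation}\label{rev}
JU_WJ^{-1}=\Theta_2U_W\Theta_2^{-1}=\epsilon_1\epsilon_2\,U_W^{-1}.
\end{equation}
The sign survives any change of $W$ and any multiplication of $U_W$ by a phase. When $\Theta_2$ is complex conjugation, (\ref{UW}) is the action $U\to WUW^t$ and (\ref{rev}) reads $U^t=\epsilon_1U$. The derivation of the COE in \cite{LS} is the case $\epsilon_1=1$.

\section{Implications of the two signs}

By (\ref{rev}), $J$ maps an eigenvector with eigenvalue $e^{i\theta}$ to one with eigenvalue $\epsilon_1\epsilon_2e^{i\theta}$. If $\epsilon_1=-1$, the two are orthogonal. We are left with $M$ independent \emph{levels} $x_j\in\R/2\pi\Z$, as follows.
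\begin{center}
\begin{tabular}{c|l|l|c|c}
$(\epsilon_1,\epsilon_2)$&spectrum&levels&$M$&$\beta$\\ \hline
$(+,+)$&no constraint&$x_j=\theta_j$&$N$&1\\
$(+,-),\ (-,+)$&invariant under $\theta\to\theta+\pi$&$x_j=2\theta_j$&$N/2$&2\\
$(-,-)$&doubly degenerate&$x_j=\theta_j$&$N/2$&4
\end{tabular}
\end{center}
In each case $Mx_j/2\pi$ is the eigenphase in units of the mean spacing. Antiunitary operators with the same square $\pm1$ are unitarily conjugate. Examples with blocks of size one or two therefore show that the discriminant of the levels, a real analytic function of $W$, is not identically zero. So the levels are distinct for Haar almost every $W$.

To justify the last column, let $Z_t$ be Brownian motion on $U(N)$, with generator
\[
\frac1{2N}\sum_X\partial_u^2f(e^{iuX}W)\big|_{u=0},
\]
where $X$ runs over a basis of Hermitian matrices orthonormal for $\Tr XY$. Choose the basis so that $JXJ^{-1}=\pm X$. Replacing $W$ by $e^{iuX}W$ leaves $U_W$ unchanged for the minus sign, and turns it into $e^{2iuX}U_W$ for the plus sign. The eigenphases of $e^{ivX}U_W$ are
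\[
\theta_a+vX_{aa}+\frac{v^2}{2}\sum_{b:\,\theta_b\ne\theta_a}|X_{ab}|^2\cot\frac{\theta_a-\theta_b}2+O(v^3).
\]
This holds for Kramers pairs as well, since $X$ is scalar on each pair. The projection onto the plus sign is $X\mapsto\frac12(X+JXJ^{-1})$. With $J_{ab}=\langle\psi_a,J\psi_b\rangle$, sums over the basis elements with that sign are therefore
\[
\sum_X|X_{ab}|^2=\tfrac12\bigl(1+\epsilon_1|J_{ab}|^2\bigr),\qquad
\sum_XX_{aa}X_{bb}=\tfrac12\bigl(\delta_{ab}+|J_{ab}|^2\bigr).
\]
We keep one eigenphase from each pair, write $\theta_{ab}=\theta_a-\theta_b$, and use $\cot\frac u2+\cot\frac{u-\pi}2=2\cot u$. In the three cases the generator becomes $2/N$ times
\[
\sum_a\partial_a^2+\tfrac12\sum_{a\neq b}\cot\tfrac{\theta_{ab}}2\,\partial_a,\quad
\tfrac12\sum_a\partial_a^2+\sum_{a\ne b}\cot\theta_{ab}\,\partial_a,\quad
\tfrac12\sum_a\partial_a^2+\sum_{a\ne b}\cot\tfrac{\theta_{ab}}2\,\partial_a .
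\]
In terms of the levels these are $2$, $4$ and $2$ times the generator of Dyson's Brownian motion \cite{Dyson},
\begin{equation}\label{dbm}
dx_j=\sqrt{\frac2{\beta M}}\,dB_j+\frac1M\sum_{k\ne j}c(x_j-x_k)\,dt,\qquad c(u)=\tfrac12\cot\tfrac u2,
\end{equation}
with the tabulated $\beta$. For $\beta\ge1$ this equation has a unique solution, free of collisions, and a unique stationary law \cite{CL}. Haar measure is stationary for $Z_t$, and we conclude:

\begin{theorem}\label{t2}
Up to a constant rescaling of time, the levels of $U_{Z_tW}$ follow (\ref{dbm}). For Haar distributed $W$ their density is proportional to $\prod_{j<k}|e^{ix_j}-e^{ix_k}|^\beta$. Structural invariance thus gives the COE, CUE and CSE to the admissible boundary conditions in the proportions $1:0:0$ if $\nu=0$, $1:1:0$ if $\nu=1$, and $1:2:1$ if $\nu=2$.
\end{theorem}

As facts about Haar matrices these densities are not new. The cases of equal signs are Dyson's, and the mixed case is an instance of the generalized Cartan decomposition, for which see \cite{EJ}. The point is that the classical involutions select among them.

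All cases occur for $d=1$. Take
\[
L_1=\begin{pmatrix}3&-2\\4&-3\end{pmatrix},\quad b_1=(0,\tfrac12),\qquad
L_2=\begin{pmatrix}1&0\\0&-1\end{pmatrix}.
\]
Then $T_1$ is free, and $\epsilon_1=(-1)^{n/2}$ for periodic states. With $b_2=0$ we recover (\ref{ex}), with $\nu=1$. With $b_2=(\frac12,\frac12)$ we have $\nu=2$, and periodic states give $\epsilon_1=\epsilon_2=(-1)^{n/2}$. For $d>1$ we append, for $j=2,\dots,d$, a block with $b_1=b_2=0$, the same $L_2$, and
\[
L_1=\begin{pmatrix}2j+1&-2\\2j(j+1)&-2j-1\end{pmatrix}.
\]
This changes neither $\nu$ nor the signs, and $A$ has simple eigenvalues.

Affine maps have many symmetries, so one might suspect that these are responsible. They are not.

\begin{proposition}\label{nosym}
If $A$ has simple eigenvalues, there is a real analytic Hamiltonian map $S_0$ with the following property. Every map in some $C^1$ neighbourhood of $C_{S_0}$ is Anosov and commutes with no $C^1$ diffeomorphism of finite order other than the identity.
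\end{proposition}

\begin{proof}
Put the origin at a fixed point, so that $T_1T_2=A$. A homeomorphism $g$ commuting with $A$ is affine \cite{AP}. If it has finite order, its linear part is an integer matrix that is diagonal, with unimodular entries, in the eigenbasis of $A$. Also $g(0)$ is fixed by $A$. So these $g$ form a finite set.

We first find a periodic orbit $\mathcal O$ with $T_1\mathcal O\ne\mathcal O$ and $g\mathcal O\notin\{\mathcal O,T_1\mathcal O\}$ for all such $g\ne1$. Let $\varLambda$ be the product of the moduli of the expanding eigenvalues. The fixed points of $A^{2k}$ number $\asymp\varLambda^{2k}$, and they equidistribute. Those with $g\xi=\xi$, $g\neq1$, are therefore a vanishing fraction. For $0<|j|\le k$, the equation $g\xi=A^j\xi$ has $O(\varLambda^k)$ solutions, by taking a determinant.

If $g\xi=A^jT_1\xi$, we move $\xi$ along its orbit to make $j\in\{0,1\}$. Then $R=g^{-1}A^jT_1$ reverses $A$ and fixes both $\xi$ and $A^k\xi$. Differences $u$ of such points solve $(R'-1)u=(R'-1)A^ku=0$, where $R'$ is the linear part of $R$. This system has full rank, since over $\R$ it implies $A^{2k}u=u$. The number of its solutions on $\Gamma$ is at most the modulus of a nonzero maximal minor, which is $O(\varLambda^k)$. Altogether we have excluded $O(k\varLambda^k)+o(\varLambda^{2k})$ points, so $\mathcal O$ exists. Let $P$ be its period.

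Take a $C^1$-small Hamiltonian map $S$ that fixes a point $y\in\mathcal O$ and is supported very near it, with $DS(y)=e^{uX}$. The map $C_S=S(T_1S^{-1}T_1)A$ retains the orbits of period $P$, and their monodromies change only on $\mathcal O$ and $T_1\mathcal O$. The matrix $A^P-A^{-P}$ is a nonzero element of $\mathfrak{sp}(2d)$, so we can choose $X$ with $\Tr XA^P\ne0$. For small $u\neq0$ the monodromy trace on $\mathcal O$ then differs from that on every $g\mathcal O$, $g\ne1$.

These finitely many inequalities are $C^1$-open. By structural stability, nearby maps are Anosov and topologically conjugate to $A$. A nontrivial $C^1$ symmetry of finite order would be conjugate to some $g\ne1$ and would preserve monodromy traces, which is impossible. Finally, we approximate the Hamiltonian of $S$ by a trigonometric polynomial.
\end{proof}

In particular, there are analytic TRI Anosov maps of the two-torus, with no symmetry of finite order, all of whose eigenphases are degenerate when $n\equiv2\pmod4$. For them the COE rule fails outright.

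\section{From ensembles to individual maps}

Theorem \ref{t2} averages over $U(N)$, and so does not yet describe any one classical map. We now put a measure on the maps $S$ themselves. Gaussian measures on Hamiltonian maps are studied in \cite{Dawid}, and averages over small deformations were proposed as a route to universality in \cite{Zirnbauer,Kaplan}.

The $-1$ eigenspace of $L_1$ is a rational Lagrangian subspace. We choose integral canonical coordinates in which it is $\{q=0\}$. Then $T_1$ acts on positions by $q\to q+q_0$, with $2q_0\in\Z^d$. Fix $s>1$, an amplitude $\kappa\in(0,1]$, and a smooth $\varphi\ge0$ that equals one on $[0,1]^d$ and is supported in $(-1,2)^d$. Define
\begin{align*}
V(q)&=\kappa\sum_{j\ge2}2^{-js}\sum_{m\in\Z^d}\zeta_{j,m}\,\varphi(2^jq-m),\\
H_t&=\kappa\sum_{k\in\Lambda}\sigma_k\bigl(B_k(t)\Re e_k+B_k'(t)\Im e_k\bigr),\qquad\sigma_k=(1+|k|)^{-s-d}.
\end{align*}
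The $\zeta_{j,m}$ are standard Gaussians depending on $m$ modulo $2^j$, the $B_k$ and $B_k'$ are Brownian motions, and all are independent. Let $K$ be the kick $p\to p+\nabla V(q)$. Let $\Psi$ be the time-one map of the Stratonovich flow with Hamiltonian $dH_t$, and let $S_0$ be any smooth Hamiltonian map. We set
\begin{equation}\label{ens}
S=S_0\Psi K,\qquad W=W_0\,W_\Psi\,e^{2\pi inV(\hat q)} .
\end{equation}
Here $W_0$ is any quantization of $S_0$, and $W_\Psi$ is the solution at time one of Schr\"odinger's equation $dW=-2\pi in\Op(\circ\,dH_t)W$. A sample $(V,H)$ is a periodically driven system. It is drawn once, and serves for all periods and all $n$.

If $s>2$, then $S$ is almost surely a canonical $C^r$ diffeomorphism for each integer $r<s-1$, and $S\to S_0$ in $C^1$, in probability, as $\kappa\to0$. For $K$ this follows from $\max_m|\zeta_{j,m}|=O(\sqrt j)$. For $\Psi$ it is the regularity theorem for stochastic flows \cite[Sec.~4.6]{Kunita}, since $\sum\sigma_k^2|k|^{2s'}<\infty$ for all $s'<s$.

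Let us check that $C_S$ is indeed the classical limit of $U_W$ when $s>2$. Identify a matrix with an element of $L^2(\Gamma)$ through the basis $\Op(e_l)$, $l\in(-n/2,n/2]^{2d}$. We claim that $U_W\Op(e_l)U_W^{-1}\to e_l\circ C_S^{-1}$ in probability. Conjugations are isometries, so it suffices to treat each factor in (\ref{UW}) and (\ref{ens}). For $\Theta_i$ and $W_0$ this is Egorov's theorem. The kick multiplies $\Op(e_l)$ by $\exp 2\pi in(V(\hat q)-V(\hat q-l_q/n))$, which tends uniformly to $\exp(2\pi i\,l_q\cdot\nabla V)$.

For the flow, iterating It\^o's formula gives Wiener chaos expansions of the quantum and classical quantities, as in \cite{LJR}. They have the same form, with $n\sin(\pi\omega(k,l)/n)$ in place of $\pi\omega(k,l)$. The drifts are diagonal in $l$ and converge, because $\sum\sigma_k^2|k|^2<\infty$. Each chaos coefficient thus converges. Both quantities have mean square norm one, so the convergence is strong. The same argument shows that for any $s>1$ the choice $\kappa=1/\log n$ makes $U_W$ a quantization of the fixed map $C_{S_0}$.

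Order the levels cyclically and put $g_j=M(x_{j+1}-x_j)/2\pi$. To allow for arbitrarily large spacings we use the variables $h_j=g_j/(1+g_j)$. The statistics we consider are
\begin{equation}\label{F}
F=\frac1M\sum_{j=1}^MG(h_j,\dots,h_{j+k-1}),
\end{equation}
where $k\le M^\gamma$ and $G:[0,1]^k\to\R$ is $M^\gamma$-Lipschitz for the supremum norm. We write $\langle F\rangle_\beta$ for the mean in the circular ensemble of size $M$. An event has \emph{overwhelming probability} if it fails with probability $O(M^{-p})$ for every $p$.

\begin{theorem}\label{t3}
Let $s>1$ and $d>2s(s-1)$, and let $\kappa$ be fixed or equal to $1/\log n$. There is $\gamma>0$ such that, for every admissible $\chi$ and every statistic (\ref{F}), the levels of $U_W$ satisfy
\[
|F-\langle F\rangle_\beta|\le M^{-\gamma}
\]
with overwhelming probability, uniformly in $G$. Here $\beta$ is given by (\ref{sign}) and the table of Sec.~3.
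\end{theorem}

By the Borel--Cantelli lemma, all joint spacing distributions converge almost surely. So do the correlation functions. Indeed, take the sum, divided by $M$, of a compactly supported Lipschitz function of the unfolded differences of $r$ levels. Group the terms by their first level, and keep those that span at most $k=\lfloor M^{\gamma/(r+1)}\rfloor$ spacings. The result has the form (\ref{F}), with Lipschitz constant $O(k^r)$. By (\ref{count}) below, nothing has been discarded, with overwhelming probability. In the circular ensemble the discarded terms have mean $O(1/k)$, because the unfolded $(r+1)$-point function is bounded \cite{Mehta}.

Now choose $s$ slightly above $r+1$, take $S_0$ from Proposition \ref{nosym}, fix a small $\kappa$, and condition on $C_S$ lying in the neighbourhood found there. This gives our main conclusion.

\begin{corollary}\label{main}
Let $r\ge1$ and $d>2r(r+1)$, and let $A$ have simple eigenvalues. There is an $\hbar$-independent ensemble of TRI Anosov maps $C_S$ of class $C^r$, without symmetries of finite order, with the following property. For almost every member, along every sequence $n\to\infty$ of admissible boundary conditions with given signs, all spacing distributions and correlation functions converge. The limits are those of the COE for $(+,+)$, of the CUE for opposite signs, and of the CSE for $(-,-)$.
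\end{corollary}

For instance, with $d=5$ and periodic states, almost every such deformation of (\ref{ex}), extended as in Sec.~3, has COE statistics along $n\equiv0$ and CUE statistics along $n\equiv2\pmod 4$. When $\nu=2$, one and the same classical map shows all three ensembles. For any $d\ge1$ we may instead take $s$ near $1$ and $\kappa=1/\log n$. The same statistics then hold for these randomized quantizations of any fixed smooth $C_{S_0}$.

We turn to the proof of Theorem \ref{t3}. Its plan, an estimate of the density followed by relaxation under Dyson's Brownian motion, is the usual one in random matrix theory; see \cite{LSY}.

The first observation is that $W_\Psi$ contains a Brownian motion on the whole of $U(N)$. For Hermitian $X$,
\[
\operatorname{Var}\Tr\bigl(X\cdot2\pi n\Op(H_1)\bigr)=(2\pi n\kappa)^2\sum_k\sigma_k^2|\Tr XD(k/n)|^2\gtrsim\kappa^2n^{2-2s}\,\frac{\Tr X^2}{N},
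\]
where we kept only $k\in(-n/2,n/2]^{2d}$ and used Parseval's identity. The generator of $W_\Psi$ is therefore $t$ times that of $Z$, with $t\asymp\kappa^2n^{2-2s}$, plus another diffusion generator. Halving $t$, we may assume that the latter is elliptic. The generator of $Z$ is a Casimir operator and commutes with it. So $W$ has the law of $Z_tW'$, where
\[
W'=W''e^{2\pi inV(\hat q)},
\]
the factors $Z_t$, $W''$ and $V$ are independent, and $W''$ has a density. By Theorem \ref{t2}, the levels of $U_W$ are distributed as the solution of (\ref{dbm}) at a time $t_*\asymp\kappa^2n^{2-2s}$, started from the levels of $U_{W'}$.

The second observation is that the kick makes these initial levels uniform on the scale $t_*$. The operator $U_{W'}$ is conjugate to
\[
U=e^{2\pi in(V(\hat q)+V(\hat q+q_0))}\,U'',
\]
with $U''$ independent of $V$. Let $j$ be the largest integer with $a=2\pi\kappa n2^{-js}\ge\log n$. There are $P=2^{jd}=n^{d/s-o(1)}$ cells $2^{-j}(m+[0,1)^d)$. Their projectors $\Pi_m$ have rank $\lesssim N/P$. As a function of $\zeta=\zeta_{j,m}$ alone, $U$ is $e^{ia\zeta Y}$ times a fixed unitary. Here $Y$ is diagonal, $Y\ge\Pi_m$, and $\operatorname{rank}Y\lesssim N/P$.

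Take $\eta=t_*/100$ and $|z|=e^{-\eta}$, and put
\[
R=zU(1-zU)^{-1},\qquad f_m=N^{-1}\Re\Tr\Pi_mR,\qquad f=\sum_mf_m .
\]
The quantity $\rho=1/(P\eta)$ is at most a negative power of $n$, since $d/s>2s-2$.

For $\Im\zeta\ge0$ the function $N^{-1}\Tr\Pi_mR$ is analytic in $\zeta$ and is $O(\rho e^{-a\Im\zeta})$. Shifting the Gaussian integral by $ia$, we find that the mean over $\zeta$ obeys $|\E_mf_m|\lesssim\rho e^{-a^2/2}$. Also $R+R^*\ge-1$, so $f_m\gtrsim-1/P$. Together these give $\E_m|f_m|\lesssim1/P$.

Let $f^{(m)}$ be the value of $f$ at $\zeta=0$. This replacement changes $R$ by an operator of rank $\lesssim N/P$ and norm $\lesssim1/\eta$, so $|f-f^{(m)}|\lesssim\rho$. As in Stein's method for concentration \cite{Chatterjee}, we write
\begin{align*}
\E f^{2p}&=\sum_m\E\,f_m\bigl(f^{2p-1}-(f^{(m)})^{2p-1}\bigr)+\sum_m\E\,(\E_mf_m)(f^{(m)})^{2p-1}\\
&\lesssim_p\rho\,\E(|f|+\rho)^{2p-2}+\eta^{-2p}e^{-a^2/2}.
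\end{align*}
The last term is smaller than any power of $n$. Hence $\E f^{2p}\lesssim_p\rho^p$.

A union bound over a fine grid now gives $|f|\le\rho^{1/3}$ on the whole circle $|z|=e^{-\eta}$, with overwhelming probability. Since $R=0$ at $z=0$, Schwarz's integral formula bounds $N^{-1}\Tr R$ itself on $|z|\le e^{-2\eta}$, with the loss of a logarithm. This trace equals $M^{-1}\sum_jue^{ix_j}/(1-ue^{ix_j})$, where $u=z$ for $\beta=1,4$ and $u=z^2$ for $\beta=2$. Define
\[
m_t(z)=\frac1M\sum_jc(x_j(t)-z),\qquad\Im z>0 .
\]
We have shown that for some $\alpha\in(0,\frac12]$, with overwhelming probability,
\begin{equation}\label{hyp}
M^{-1+\alpha}\le t_*\le1,\qquad|m_0(z)-\tfrac i2|\le\varepsilon:=M^{-\alpha}\quad\text{for }\Im z\ge t_*/20 .
\end{equation}

\section{Relaxation of the levels}

Theorem \ref{t3} now follows from a statement about (\ref{dbm}) alone. Results of this type on the line are known \cite{LSY}. We need the circle, all three values of $\beta$, and overwhelming probability, so we give a direct proof.

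\begin{proposition}\label{relax}
Let $\beta\ge1$, and let distinct initial levels satisfy (\ref{hyp}). With $\gamma=\alpha/20$, every statistic (\ref{F}) obeys $|F(x(t_*))-\langle F\rangle_\beta|\le M^{-\gamma}$ with overwhelming probability.
\end{proposition}

We lift the levels to $\R$, so that $x_{j+M}=x_j+2\pi$, and write $\|u\|$ for the distance from $u$ to $2\pi\Z$. Let $0<\delta\le\alpha/100$ and $\eta_*=M^{-1+2\delta}$.

\medskip\noindent\emph{The density on short scales.}
We use the method of characteristics, as in \cite{HL}. The identities $c'=-c^2-\frac14$ and $c(u-v)(c(v)-c(u))=c(u)c(v)+\frac14$ give
\[
dm_t=\Bigl[m_tm_t'+\Bigl(\frac1\beta-\frac12\Bigr)\frac{m_t''}M\Bigr]dt+\sqrt{\frac2\beta}\,M^{-3/2}\sum_jc'(x_j-z)\,dB_j .
\]
For $t_*/2\le t\le t_*$ and $\Im z\ge0$, the map $v\mapsto z+tm_0(v)$ is a contraction of $\{\Im v\ge t/4\}$, by (\ref{hyp}) and Cauchy's estimate. Let $\bar m_t(z)$ be the value of $m_0$ at its fixed point. This function is analytic and periodic, tends to $i/2$ as $\Im z\to\infty$, and satisfies $|\bar m_t-i/2|\le\varepsilon$.

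Fix $v$ with $t_*/8\le\Im v\le2$. Put $z_t=v-tm_0(v)$, $\eta_t=\Im z_t$ and $\Delta_t=m_t(z_t)-m_0(v)$. We stop when $\eta_t=\eta_*/2$, or $t=t_*$, or $|\Delta_t|=M^\delta/(M\eta_t)$. Until then $\Im m_t(z_t)=(1+O(M^{-\delta}))|\dot\eta_t|$, where $|\dot\eta_t|$ is a constant close to $\frac12$. At a point of height $\eta\le2$,
\[
|m'|\le\frac{\Im m}\eta,\qquad|m''|\lesssim\frac{\Im m}{\eta^2},\qquad\frac1M\sum_j|c'(x_j-z)|^2\lesssim\frac{\Im m}{\eta^3},
\]
the first bound being the Schwarz--Pick inequality.

The leading drift of $\Delta_t$ is $\Delta_tm_t'$. The integral of the $m''$ term, and the square root of the quadratic variation, are both $O(1/M\eta_t)$. The exponential martingale inequality, applied on dyadic ranges of $\eta_t$, gives with overwhelming probability
\[
|\Delta_t|\le\frac{M^{\delta/2}}{M\eta_t}+(1+O(M^{-\delta}))\int_0^t\frac{|\dot\eta_u|}{\eta_u}|\Delta_u|\,du .
\]
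The Gr\"onwall factor between times $u$ and $t$ is at most $2\eta_u/\eta_t$. Hence $|\Delta_t|\lesssim M^{\delta/2}\log M/(M\eta_t)$, and the third stopping condition is never met.

Now let $v$ run over a grid of mesh $M^{-10}$, and use that $m_t$ is $O(M^2)$-Lipschitz at heights above $\eta_*/2$. With overwhelming probability we obtain
\begin{equation}\label{local}
|m_t(z)-\bar m_t(z)|\lesssim\frac{M^\delta}{M\Im z}\qquad(\eta_*\le\Im z\le1,\ \ t_*/2\le t\le t_*).
\end{equation}
In particular, at all these times,
\begin{equation}\label{count}
\text{every arc of length $\eta_*$ contains $O(M\eta_*)$ levels.}
\end{equation}
This holds for arbitrarily small $\delta$. From here on we take $\delta=\alpha/100$.

Set
\[
\lambda=M^{1-\alpha/2},\qquad\tau=2\lambda^{-1}\log M,\qquad t_0=t_*-\tau\ge t_*/2 .
\]
Define a diffeomorphism $\Phi$ of the circle by $\Phi'(\theta)=2\Im\bar m_{t_0}(\theta+i\eta_*)$. Then $|\Phi'-1|\le2\varepsilon$ and $|\Phi''|\lesssim\varepsilon/\eta_*$.

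Let $\mathcal D(\theta)$ be $2\pi/M$ times the counting function of $x(t_0)$, minus $\theta$, centred to have mean zero. Its harmonic extension has gradient $(2\Im m_{t_0}-1,\,2\Re m_{t_0})$. We integrate (\ref{local}) vertically; above height one, $m_{t_0}-\bar m_{t_0}$ decays exponentially by Schwarz's lemma. This shows that $\mathcal D(\theta+i\eta_*)$ equals $\Phi(\theta)-\theta$, up to a constant and an error $O(M^{\delta-1}\log M)$. By (\ref{count}), the Poisson average $\mathcal D(\theta+i\eta_*)$ differs from $\mathcal D(\theta)$ by $O(\eta_*\log M)$. Therefore
\begin{equation}\label{rigid}
\Phi(x_j(t_0))=2\pi j/M+\text{const}+O(\eta_*\log M).
\end{equation}

\medskip\noindent\emph{Concentration in equilibrium.}
Let $\mu$ be the law of the spacings $g=(g_1,\dots,g_M)$ in the circular ensemble, and let $p$ be its density on the simplex. We exploit convexity as in \cite{Maurey}; for the log-gas compare \cite{EHL}. The functions $-\log\sin(u/2)$ and $\log u-\log\sin(u/2)$ are convex on $(0,2\pi)$. Moreover $|h_j-h_j'|\le|g_j-g_j'|/(g_j+g_j')$. Hence
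\[
\frac{p(\frac12(g+g'))}{\sqrt{p(g)p(g')}}\ge\prod_j\Bigl(\frac{g_j+g_j'}{2\sqrt{g_jg_j'}}\Bigr)^\beta\ge\exp\Bigl(\frac\beta2\sum_j(h_j-h_j')^2\Bigr).
\]
On the other hand,
\begin{equation}\label{lip}
|F(g)-F(g')|\le M^{2\gamma-1}\sum_j|h_j-h_j'| .
\end{equation}
Suppose that the values of $F$ on two sets are separated by $u$. By (\ref{lip}), Cauchy--Schwarz and the Pr\'ekopa--Leindler inequality, the product of their measures is at most $\exp(-M^{1-4\gamma}u^2)$. Thus
\begin{equation}\label{conc}
\mu\bigl(|F-\operatorname{median}F|\ge u\bigr)\le4\exp(-M^{1-4\gamma}u^2).
\end{equation}
In particular the median and the mean differ by $O(M^{2\gamma-1/2})$.

\medskip\noindent\emph{Coupling to equilibrium.}
We drive a second system with the same noise, as in \cite{BEYY}, and steer it towards the first by a change of measure, as in \cite{ATW}.

In the circular ensemble, the largest deviation of the number of levels in an arc from its mean is $O(\log M)$ with probability tending to one \cite[Theorem 1.2 and its corollary]{CMN}. So the event
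\[
\max_j|y_j-y_1-2\pi(j-1)/M|\le\eta_*
\]
has $\mu$-measure at least $\frac12$. Draw the spacings of $y(t_0)$ independently from $\mu$ conditioned on this event, and put $y_1(t_0)=\Phi(x_1(t_0))$. Write
\[
\tilde x_j=\Phi(x_j),\qquad w=\tilde x-y,\qquad Y=\sum_jw_j^2 .
\]
By (\ref{rigid}), $Y(t_0)\le Y_0:=M^{-1+6\delta}$.

Let $y$ solve (\ref{dbm}) with the same $B_j$ and the additional drift $\lambda w_j$. We switch this drift off as soon as $Y\ge2Y_0$ or (\ref{count}) fails. The extra drift is bounded, so Girsanov's theorem shows that $y$ has no collisions.

Write $x_{ji}=x_j-x_i$, and similarly for the other variables. The interactions contribute $M^{-1}\sum_{i<j}I_{ij}$ to the drift of $Y/2$, where
\begin{align*}
I_{ij}={}&w_{ji}\bigl[c(\tilde x_{ji})-c(y_{ji})\bigr]+w_{ji}\bigl[\Phi'(x_j)c(x_{ji})-c(\tilde x_{ji})\bigr]\\
&+w_i\bigl[\Phi'(x_j)-\Phi'(x_i)\bigr]c(x_{ji}).
\end{align*}
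Put $\varrho=|w_{ji}|/\|\tilde x_{ji}\|$. As long as the drift is on, $|w_{ji}|\le\pi$, and the first term equals
\[
-\frac{w_{ji}\sin(w_{ji}/2)}{2\sin(\tilde x_{ji}/2)\sin(y_{ji}/2)}\le-\frac2\pi\,\frac{\varrho^2}{1+\varrho}.
\]
The second term is $O(\varepsilon\varrho)$. The sum of the two is therefore bounded above both by $O(\varepsilon^2)$ and by $O(\varepsilon\varrho)$. The third term is $O(\varepsilon|w_i|/(\|x_{ji}\|+\eta_*))$.

We use the bound $O(\varepsilon^2)$ for the $O(M^2\eta_*)$ pairs with $\|x_{ji}\|\le\eta_*$, and the bound $O(\varepsilon\varrho)$ for all other pairs. By (\ref{count}),
\[
\sum_j(\|x_{ji}\|+\eta_*)^{-1}\lesssim M\log M .
\]
Consequently
\[
\frac1M\sum_{i<j}I_{ij}\lesssim\varepsilon^2M^{2\delta}+\varepsilon\sqrt{MY}\,\log M .
\]
The It\^o terms $\sum_jw_j\Phi''(x_j)/\beta M$ and $\sum_j(\Phi'(x_j)-1)^2/\beta M$ obey the same bound. The steering contributes $-\lambda Y$. It follows that
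\[
dY\le\bigl[-\lambda Y+O(\varepsilon^2M\lambda^{-1}\log^2M)\bigr]dt+d\mathcal M ,
\]
where $\mathcal M$ is a martingale with total quadratic variation $\lesssim\varepsilon^2Y_0\tau/M\lesssim M^{-3-\alpha}$. With overwhelming probability $\sup|\mathcal M|\le M^{-3/2}$, and integration gives
\[
Y(t)\le e^{-\lambda(t-t_0)}Y_0+O(M^{-1-\alpha}\log^2M).
\]
So, with overwhelming probability, the drift is never switched off and $Y(t_*)\lesssim M^{-1-\alpha}\log^2M$. The map $\Phi$ changes each spacing by a factor $1+O(\varepsilon)$. Then (\ref{lip}) yields
\begin{equation}\label{close}
|F(x(t_*))-F(y(t_*))|\lesssim M^{2\gamma}\bigl(\varepsilon+\sqrt{MY(t_*)}\bigr)=o(M^{-\gamma}).
\end{equation}

It remains to account for the steering. Let $\mathbb Q$ be the Girsanov measure that removes it. Under $\mathbb Q$ the process $y$ solves (\ref{dbm}), so the law of its spacings at time $t_*$ is at most $2\mu$. The shift of the Brownian motions has squared norm
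\[
\lesssim M\lambda^2Y_0\tau\lesssim M^{1-0.44\alpha}\log M ,
\]
and this also bounds $\log\E_{\mathbb Q}(d\mathbb P/d\mathbb Q)^2$. By Cauchy--Schwarz and (\ref{conc}), the probability that $F(y(t_*))$ is further than $M^{-\gamma}/3$ from the median is at most
\[
\sqrt8\,\exp\bigl(O(M^{1-0.44\alpha}\log M)-\tfrac1{18}M^{1-0.3\alpha}\bigr).
\]
This is smaller than any power of $M$. Together with (\ref{close}), it proves Proposition \ref{relax} and hence Theorem \ref{t3}.\qed

\section{Conclusions}

Time-reversal invariance does not by itself select an ensemble for a map. Two involutions are involved, and each carries a sign. On the torus, the orthogonal ensemble belongs to every admissible boundary condition exactly when both involutions have fixed points. With this amendment, the prediction of structural invariance becomes a theorem for almost every member of an $\hbar$-independent family, for all correlation functions and for up to $N^\gamma$ consecutive spacings. No invariant measure on the canonical group was required. A heat kernel was enough, because its quantization contains the heat kernel of $U(N)$.

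The mixed case also shows how the usual factor of two for time-reversed orbits can coexist with unitary statistics. All odd traces of $U$ vanish. For Haar distributed $W$, the mean of $|\Tr U^{t}|^2$ is $2t$ at even times $t\le N$. The orthogonal enhancement is thus present at every second step, and the average slope is the unitary one.

Several limits should be kept in mind. The proof of Theorem \ref{t3} draws on the Fourier components of the Hamiltonian at the scale of the wavelength, and it does not use hyperbolicity. This is why, for a fixed classical system, the smoothness and the dimension are tied together. The level statistics of a prescribed analytic map with its bare quantization remain open, although the signs and the degeneracies they force are established there too. We have not treated time-independent Hamiltonians. For them the mixed case cannot arise, since the two involutions of a time-$t$ map are conjugate by the flow over time $t/2$. Finally, it would be interesting to extend Theorem \ref{t1} to curved phase spaces and to maps with further discrete symmetries.

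\end{document}
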